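\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[left=2.4cm,right=2.4cm,top=2.2cm,bottom=2.2cm]{geometry}
\usepackage{hyperref}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\X{\mathcal{X}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\vor}{vor}
\DeclareMathOperator*{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}
\title[Crystallization of hard spheres on a grid]{Crystallization of hard spheres on every sufficiently fine cubic grid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the hard-sphere model on $\Z^3$ with Euclidean exclusion distance $D$ has a phase transition for every sufficiently large $D$: at high activity there is long-range positional order, and no extremal Gibbs measure is translation invariant. For the same $D$ we show that the maximal packing density is attained by a sublattice, and we describe all periodic packings attaining it.

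The proofs rest on a linear stability estimate for the Kepler problem, derived from the local inequality of Hales and Ferguson, and on a multiscale expansion which allows infinitely many layered ground states.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Place non-overlapping balls of diameter $D$ in space, with their centres in $\Z^3$. How dense can such an arrangement be? Does a \emph{random} arrangement of high density order itself into a crystal? We call $\omega\subset\Z^3$ a \emph{$D$-packing} if its points are at mutual Euclidean distances at least $D$. A \emph{Gibbs measure} of activity $\lambda>0$ is a probability measure on $D$-packings under which, given the configuration outside a finite set $\Lambda$, each compatible configuration inside has probability proportional to $\lambda^{|\omega\cap\Lambda|}$. This measure is unique for small $\lambda$. The model has a \emph{phase transition} if uniqueness fails for some larger $\lambda$.

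After rescaling, this is the classical hard-sphere gas on a grid of mesh $1/D$. Freezing of that gas was observed numerically in 1957 \cite{AW}, but it remains unproved in $\R^3$; see Bowen, Michelen and Perkins \cite{BMP} for the hyperbolic plane. On a grid there are general criteria for crystallization, due to Jauslin and Lebowitz \cite{JL} and to He and Jauslin \cite{HJ}. To apply them one must first solve the packing problem, whose answer depends on the arithmetic of $D$. The closest earlier results are the following.

\begin{enumerate}
\item[(i)] Dobrushin \cite{Dob} proved the phase transition for nearest-neighbour exclusion, that is, for $D^2=2$.
\item[(ii)] On $\Z^2$, the work of Mazel, Stuhl and Suhov \cite{MSS2} and of Krachun \cite{Kra} gives crystallization for all large $D$.
\item[(iii)] On $\Z^3$, Mazel, Stuhl and Suhov \cite{MSS3} solved the packing problem for $D^2\le12$ and for $D^2=2\ell^2$ with $\ell\in\Z$. For most of these values they also obtained complete or partial phase diagrams.
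\end{enumerate}

The values $D^2=2\ell^2$ are special because $\Z^3$ then contains a face-centred cubic lattice of minimal distance exactly $D$, so the following theorem \cite{Hal05,HF} is sharp on the grid.

\begin{theorem}[Hales, Ferguson]\label{kepler}
A subset of $\R^3$ with mutual distances at least $D$ has upper density at most $\sqrt2/D^3$.
\end{theorem}

For the remaining large values of $D$, as far as we know, neither question had been answered. The purpose of this paper is to treat all of them. Throughout, $m=m(D)$ is the least index of a sublattice of $\Z^3$ which is a $D$-packing.

\begin{theorem}\label{main}
There is an absolute constant $D_0$ such that for every $D\ge D_0$ there exist $\lambda_D,\gamma_D>0$ with the following property. If $\lambda\ge\lambda_D$, then every translation invariant Gibbs measure $\mu$ satisfies $\mu(0\in\omega)\ge1/(2m)$ and
\[
\mu(0\in\omega,\ x\in\omega)\le\lambda^{-\gamma_D}\qquad\text{whenever }0<\dist(x,m\Z^3)\le D/2 .
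\]
Moreover, no extremal Gibbs measure is translation invariant. In particular, there is more than one Gibbs measure.
\end{theorem}

To describe the densest packings we need some notation. Let $u_1,u_2$ be unit vectors at angle $\pi/3$, and let $u_3$ be orthogonal to both, of length $\sqrt{2/3}$. Put
\[
H=\Z u_1+\Z u_2,\qquad t_\pm=u_3\pm\tfrac13(u_1+u_2),\qquad L_\pm=H+\Z t_\pm .
\]
For a word $w\in\{+,-\}^\Z$ let $\mathcal P(w)$ be the union of the \emph{layers} $z_k+H$, where $z_0=0$ and $z_{k+1}-z_k=t_{w_k}$. The congruent copies of the sets $\mathcal P(w)$ are the \emph{Barlow packings}.

A \emph{stacking} is a set $z+A\mathcal P(w)$, where $z\in\Z^3$, the matrix $A$ is within operator distance $1$ of $D\cdot O(3)$, and $AL_\epsilon\subset\Z^3$ is a $D$-packing for each sign $\epsilon$ occurring in $w$. For large $D$ a stacking is itself a $D$-packing, because non-adjacent layers are more than $D$ apart. We call it a \emph{ground state} if the index $|\det A|/\sqrt2$ of these lattices equals $m$.

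A site $x\in\Z^3$ is \emph{correct} for a $D$-packing $\omega$ if $\omega$ agrees with some ground state on the ball $B(x,10D)$. We write $S(\omega)$ for the set of incorrect sites.

\begin{theorem}\label{packing}
For every $D\ge D_0$ there is $c_D>0$ such that every periodic $D$-packing $\omega$, with fundamental domain $T\subset\Z^3$, satisfies
\begin{equation}\label{peierls}
|\omega\cap T|\le\frac{|T|}{m}-c_D\,|S(\omega)\cap T| .
\end{equation}
The maximal density of a $D$-packing is $1/m$, and the periodic $D$-packings attaining it are exactly the periodic ground states.
\end{theorem}

\begin{remark}
The constant $D_0$ comes from compactness arguments and is not explicit. We have no useful control of $\lambda_D$ as $D\to\infty$, so Theorem~\ref{main} does not yield a phase transition in the continuum.
\end{remark}

The mechanism behind Theorem~\ref{packing} is a comparison of two scales. By equidistribution, some sublattice comes within a factor $1-o(1/D)$ of the bound in Theorem~\ref{kepler}. On the other hand, a local distortion of a Barlow packing costs volume \emph{linearly}. Hence a competitive packing is, at most places, much closer than one mesh to a Barlow packing. Its edges are integer vectors, so the approximate linear relations among them are exact.

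Inequality \eqref{peierls} is a Peierls condition. The next example shows why Theorem~\ref{main} does not then follow from the usual Pirogov--Sinai theory.

\begin{example}
Let $D=\sqrt2\,\ell$ with $3\mid\ell$, and let $A$ send $u_1,u_2,u_3$ to $\ell(1,-1,0)$, $\ell(1,0,-1)$ and $-\frac{2\ell}{3}(1,1,1)$. Then $A\mathcal P(w)$ is a ground state for every word $w$, and so are its images under the symmetries of the cube. Thus there may be uncountably many ground states, layered in several directions.
\end{example}

We do not determine which words are favoured at high activity, as the theory of Bricmont and Slawny \cite{BS} would require. Instead we remove isolated defects scale by scale, and show that the surviving ones are rare whichever words are favoured. This uses several known ideas: the islands of errors of G\'acs \cite{Gac}, in the form of Durand, Romashchenko and Shen \cite{DRS}; contour renormalization, as in Bricmont and Kupiainen \cite{BK}; the stable contours of Zahradn\'ik \cite{Zah}; and the Ma\~n\'e lemma of ergodic optimization \cite{Bou}. Ground states layered in one fixed direction were treated by Holick\'y and Zahradn\'ik \cite{HZ}. The use of Hales's work to obtain a Peierls condition goes back to \cite{MSS3}.

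Section~\ref{sec:prelim} collects the facts we need on Barlow packings and on the proof of Theorem~\ref{kepler}. Section~\ref{sec:cont} contains the linear stability estimate, and Section~\ref{sec:grid} the proof of Theorem~\ref{packing}. The expansion is constructed in Section~\ref{sec:islands}, and Theorem~\ref{main} is proved in Section~\ref{sec:gibbs}.

\section{Preliminaries}\label{sec:prelim}

Until the end of the proof of Theorem~\ref{packing}, the letters $c,C$ denote positive absolute constants.

\subsection{Definitions and properties of Barlow packings}\label{ss:barlow}
A \emph{unit packing} is a set $X\subset\R^3$ with mutual distances at least $1$. It is \emph{saturated} if no point can be added. The \emph{neighbours} of $v\in X$ are the other points of $X$ within distance $1.255$. We write $\Omega(v)$ for the Voronoi cell of $v$ and put
\[
h(v)=\vol\Omega(v)-1/\sqrt2 .
\]
In a Barlow packing each point has twelve neighbours, forming either the \emph{fcc} or the \emph{hcp} arrangement. Conversely, a non-empty unit packing in which every point is touched by one of these two arrangements is a Barlow packing \cite[Section~1.3]{Hal12}.

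The \emph{strain} $s(v)$ is the least $\eta\le1$ such that the neighbours of $v$ can be matched bijectively with an fcc or hcp arrangement centred at $v$, each being moved by at most $\eta$. If there is no such $\eta$, we put $s(v)=1$.

A Barlow packing is the vertex set of a tiling by regular tetrahedra and octahedra, which we call \emph{cells}. Each cell lies between two consecutive layers, and each vertex belongs to eight tetrahedra and six octahedra. Every point of a cell is within $1/\sqrt2$ of one of its vertices. On the other hand, a vertex is at distance at least $\sqrt{2/3}$ from any cell, or face of a cell, not containing it. So each cell is covered by the Voronoi cells of its own vertices, and this persists under small perturbations.

\subsection{Properties of the Hales--Ferguson score}
We use the following form of the local inequality behind Theorem~\ref{kepler}. Parts (a)--(c) record the construction in \cite[Sections~4--7]{Hal05} and \cite{HF}, and part (d) is the main result stated in \cite[Section~1]{Hal05}. We have halved all lengths.

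\begin{theorem}[Hales, Ferguson]\label{HF}
To a saturated unit packing $X$ one can attach a family $\mathcal Q$ of tetrahedra with vertices in $X$, sets $VC(v)\subset B(v,2)$ for $v\in X$, and uniformly bounded numbers $A_1(Q,v)$ for the vertices $v$ of each $Q\in\mathcal Q$, with the following properties.
\begin{enumerate}
\item[(a)] Five edges of each $Q\in\mathcal Q$ join neighbours, and the sixth is shorter than $\sqrt2$.
\item[(b)] The sets $VC(v)$ partition $\R^3$ up to a null set. Almost every $x\in\Omega(v)$ belongs to $VC(v)$, unless the segment from $v$ to $x$ crosses a \emph{barrier}, that is, a triangle of mutual neighbours or a face of some $Q\in\mathcal Q$.
\item[(c)] We have $\sum_{v\in Q}A_1(Q,v)=0$, and $A_1(Q,v)$ is a fixed multiple of $\vor(Q,v)-\operatorname{sc}(Q,v)$, where these two functions are described below.
\item[(d)] The quantity
\[
\tau(v)=\vol VC(v)+\sum_{Q\ni v}A_1(Q,v)-1/\sqrt2
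\]
is the value of a non-negative continuous function on a compact space of local configurations, the decomposition stars. This function vanishes only when the neighbours of the centre form an fcc or hcp arrangement.
\end{enumerate}
\end{theorem}

Up to normalization, $\vor(Q,v)$ is the volume of the sector of $B(v,1/2)$ spanned by $Q$, minus $\delta_{\rm oct}$ times the volume of the part of $Q$ nearest to $v$, continued analytically in the edge lengths. Here $\delta_{\rm oct}$ is the density of the balls in a regular octahedral cell. The score $\operatorname{sc}(Q,v)$ is a convex combination of the four numbers $\vor(Q,\cdot)$, chosen by a case distinction. In one case one adds half the difference of the values of a truncated version of $\vor$ at the two ends of the long edge.

By (d), for each $\eta>0$ the number $\tau(v)$ is bounded away from zero when $s(v)\ge\eta$.

\subsection{Approximating a similarity by an integer matrix}
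Put $\delta=m/D^3-1/\sqrt2$.

\begin{lemma}\label{weyl}
We have $\delta=o(1/D)$ as $D\to\infty$.
\end{lemma}

\begin{proof}
Let $O$ be Haar distributed in $SO(3)$. For a non-zero integer matrix $K$, the function $\operatorname{tr}(K^tO)$ is real analytic and non-constant on the connected manifold $SO(3)$, so its distribution has a density. By the Riemann--Lebesgue lemma and Weyl's criterion, $tO$ becomes equidistributed modulo integer matrices as $t\to\infty$.

Fix $\varepsilon>0$ and let $t=D/\sqrt2+\varepsilon$. For large $D$, some integer matrix is within operator distance $\varepsilon$ of $t\cdot SO(3)$. It maps $\{x\in\Z^3:x_1+x_2+x_3\text{ even}\}$ to a $D$-packing of index at most $2(t+\varepsilon)^3$. Thus $\delta\le C\varepsilon/D$, while $\delta\ge0$ by Theorem~\ref{kepler}.
\end{proof}

\section{Stability for packings of $\R^3$}\label{sec:cont}

We begin with the local picture where the strain is small.

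\begin{lemma}\label{local}
There are $r_0\ge50$ and $\eta_0>0$ with the following property. Let $X$ be a unit packing, let $v\in X$, and suppose that $\bar s(v):=\max_{X\cap B(v,r_0)}s\le\eta_0$. Then there are a Barlow packing $Y\ni v$ and an injection $Y\cap B(v,40)\to X$ which moves points by at most $C\bar s(v)$, and whose image contains $X\cap B(v,39)$. Moreover,
\begin{equation}\label{edges}
s(v)\le C\max_e(|e|-1),
\end{equation}
where $e$ runs over the edges of the images of the fourteen cells at $v$.
\end{lemma}

\begin{proof}
Let $\eta_0\to0$ and $r_0\to\infty$. Any limit of such packings, centred at $v$, is a Barlow packing by Section~\ref{ss:barlow}. So we may assume that an injection exists on $B(v,50)$ with displacements as small as we like. The edges of the perturbed cells then have lengths in $[1,1+\bar s(v)]$.

The regular tetrahedron and octahedron are infinitesimally rigid. By the inverse function theorem, their $6$, respectively $12$, edge lengths are smooth local coordinates modulo rigid motions. So a perturbed cell with edges in $[1,1+\eta]$ is within $C\eta$ of a regular one. Adjacent cells share a triangle, and hence the corresponding rigid motions differ by $O(\eta)$. Following chains of boundedly many cells, and moving $Y$ rigidly, we obtain the bound on the displacements. The same argument for the cells at $v$ gives \eqref{edges}. There is no room for further points of $X$, since $Y$ has covering radius $1/\sqrt2$.
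\end{proof}

Call $v$ \emph{tame} if $\bar s(v)\le\eta_0$. The weight in the next statement will let us apply it only near the defects of a packing.

\begin{prop}\label{linear}
There is $r_1>0$ such that for every saturated unit packing $X$ and every bounded function $\chi\ge0$ on $\R^3$ of bounded support,
\begin{equation}\label{weighted}
\sum_{v\in X}\chi(v)h(v)\ge c\sum_{v\in X}\chi(v)s(v)-C\mathcal E,\qquad\text{where }\ \mathcal E=\sum_{v\in X}s(v)\osc_{B(v,r_1)}\chi .
\end{equation}
If instead $X$ and $\chi$ are periodic, the same holds with sums over a period.
\end{prop}

\begin{proof}
Suppose that near each $v$ we make boundedly many transfers of size $O(\bar s(v))$ between the values of $h$ at points within bounded distance of $v$. If $r_1$ is large enough, this changes $\sum\chi h$ by $O(\mathcal E)$. We call such transfers \emph{harmless}. Near a point which is not tame, every bounded transfer is harmless.

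\medskip\noindent\textit{Step 1: large strain.} We claim that $\tau$ is obtained from $h$ by harmless transfers. One passes $\vol(\Omega(v)\cap VC(v'))$ from $v$ to $v'$, and then distributes the amounts $A_1(Q,\cdot)$, which have sum zero. It suffices to consider tame $v$.

By Theorem~\ref{HF}(a) and Lemma~\ref{local}, each $Q\in\mathcal Q$ near $v$ is within $C\bar s(v)$ of a regular tetrahedron, or of one of the four quarters into which a diagonal divides a regular octahedron. For the regular tetrahedron, the four values of $\vor$ are equal. For the exact quarter they all vanish: by symmetry, the quarter contains the same fraction of the sector at a vertex as of the part of the octahedron nearest to that vertex. The truncated values at the two ends of the diagonal agree, again by symmetry. Thus every formula allowed for $A_1$ vanishes at the exact shapes. These formulas are Lipschitz in the edge lengths there, so $A_1(Q,\cdot)=O(\bar s(v))$.

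In a Barlow packing, a face of a cell or of a quarter which does not have $v$ as a vertex is at distance at least $1/\sqrt2$ from $v$. By Theorem~\ref{HF}(b), almost all of $\Omega(v)\setminus VC(v)$ therefore lies outside $B(v,1/\sqrt2-C\bar s(v))$. Since $\Omega(v)\subset B(v,1/\sqrt2+C\bar s(v))$, this set has volume $O(\bar s(v))$. The claim follows, and Theorem~\ref{HF}(d) gives
\begin{equation}\label{step1}
\sum\chi h\ge c\sum_{s(v)>\eta_0}\chi(v)-C\mathcal E .
\end{equation}

\medskip\noindent\textit{Step 2: small strain.} Start again from $h$. The perturbed cells at a tame point are determined by the neighbour graph. For each cell $P$ with a tame vertex, share $\vol P$ equally among its $n_P$ vertices, instead of according to their Voronoi cells. For a regular cell the two rules agree, so these transfers are harmless. The new value at a tame point $v$ is
\[
\sum_{P\ni v}\frac{\vol P-\vol P_{\rm reg}}{n_P},
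\]
where $P_{\rm reg}$ is the regular cell with unit edges. Near $P_{\rm reg}$ the volume is a smooth function of the edge lengths. Its partial derivatives at $P_{\rm reg}$ are equal by symmetry and positive by scaling. All edges have length at least $1$, so by \eqref{edges} the new value is at least $cs(v)$.

At the other points the new value is bounded, and each of them is within $r_0$ of a point of strain greater than $\eta_0$. Hence
\[
\sum\chi h\ge c\sum\chi s-C\sum_{s(v)>\eta_0}\chi(v)-C\mathcal E .
\]
Adding a large multiple of \eqref{step1} proves \eqref{weighted}. In the periodic case, multiply $\chi$ by the indicator of a large cube and let the cube grow.
\end{proof}

\section{Stability for packings of $\Z^3$}\label{sec:grid}

On the grid, a strain well below $1/D$ forces exact structure.

\begin{lemma}\label{round}
There is $\varepsilon_0>0$ such that the following holds for large $D$. Let $\omega$ be a $D$-packing, let $X\supset\omega/D$ be a unit packing, and let $v\in X$. Suppose that all points of $X\cap B(v,r_0)$ belong to $\omega/D$ and have strain at most $\varepsilon_0/D$. Then either $h(v)\ge\delta+D^{-3}$, or $h(v)=\delta$ and $\omega$ agrees with a ground state on $B(Dv,20D)$.
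\end{lemma}

\begin{proof}
Apply Lemma~\ref{local} and dilate by $D$. If $\varepsilon_0$ is small, each edge of $DY$ near $Dv$ corresponds to a difference of two points of $\omega$, which is an integer vector within $1/50$ of it. Equal edge vectors therefore correspond to equal integer vectors.

Consider the layers meeting $B(v,22)$. Let $u_1',u_2',t_\pm'$ be the integer vectors corresponding to $u_1,u_2,t_\pm$, for the signs which occur between these layers. If both signs occur, then $3(t_+'-t_-')-2(u_1'+u_2')$ is an integer vector of length at most $1/5$, so it vanishes. In either case one linear map $A$ sends the unprimed vectors to the primed ones, and it is within distance $1$ of $D\cdot O(3)$. Following paths of edges, we see that $\omega$ agrees on $B(Dv,20D)$ with $Dv+A\mathcal P(w)$. Here $w$ is extended using only the signs that occur.

For such a sign $\epsilon$, the twelve unit vectors of $L_\epsilon$ are mapped to differences of points of $\omega$. All other non-zero vectors of $L_\epsilon$ have length at least $\sqrt2$. So $AL_\epsilon\subset\Z^3$ is a $D$-packing, and $Dv+A\mathcal P(w)$ is a stacking.

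The slab between two consecutive layers is covered by the Voronoi cells of these two layers, and a point reflection exchanges them. Each layer thus receives half of the slab, and $D^3\vol\Omega(v)$ equals the index of $AL_\epsilon$. This is an integer not smaller than $m$, and it equals $m$ precisely when the stacking is a ground state.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{packing}]
We may assume that the periods of $\omega$ are long. Extend $\omega/D$ periodically to a saturated unit packing $X$, by adding $n$ points of $\R^3$ per period. All sums and cardinalities below refer to one period. We have
\begin{equation}\label{deficit}
\frac{|T|-m|\omega\cap T|}{D^3}=\frac{m}{D^3}\,n+\sum_{v\in X}(h(v)-\delta).
\end{equation}
Let $E$ consist of the added points and the points of strain greater than $\varepsilon_0/D$, and put
\[
\chi(x)=\min\bigl\{1,\ e^{-\vartheta(\dist(x,E)-r_0)}\bigr\}.
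\]
If $\vartheta>0$ is a small absolute constant, the error term in \eqref{weighted} is at most half of the main term. Also $\sum\chi\le C|E|$. By Lemma~\ref{weyl}, for large $D$ we get
\[
\frac{m}{D^3}\,n+\sum\chi(h-\delta)\ge\frac n{\sqrt2}+\frac{c\,\varepsilon_0}{2D}(|E|-n)-C\delta|E|\ge\frac{c\,\varepsilon_0}{4D}|E| .
\]
Lemma~\ref{round} applies wherever $\chi(v)<1$, so every term of $\sum(1-\chi)(h-\delta)$ is non-negative. Let $E'$ be the set of points with $\dist(v,E)>r_0+1$ and $h(v)>\delta$. Each of these contributes at least $cD^{-3}$. Hence \eqref{deficit} is at least $cD^{-3}(|E|+|E'|)$.

If $x$ is an incorrect site, then by saturation $x/D$ is within distance $1$ of some $v\in X$. By Lemma~\ref{round}, $v$ belongs to $E'$ or lies within $r_0+1$ of $E$. So $|S(\omega)\cap T|\le CD^3(|E|+|E'|)$, which proves \eqref{peierls}.

The density bound follows by repeating a large piece of an arbitrary packing periodically. A periodic packing of density $1/m$ has no incorrect site; in particular, ground states exist. By Lemma~\ref{patch}(i) below, such a packing agrees with a ground state on every ball. The set of ground states is closed, so the packing is one of them.
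\end{proof}

From now on $D\ge D_0$ is fixed, and constants may depend on $D$. Only finitely many matrices $A$ occur in ground states. We record two further properties of ground states.

\begin{lemma}\label{patch}
There is $q\ge2$ such that the following hold for every $D$-packing $\omega$ and every $x$.
\begin{enumerate}
\item[(i)] If $r\ge20D$ and all sites of $B(x,qr)$ are correct, then $\omega$ agrees with a ground state on $B(x,r)$.
\item[(ii)] If $20D\le r'\le r/10$ and all sites $y$ with $r'<|y-x|\le qr$ are correct, then $\omega$ agrees with a ground state on $\{2r'\le|y-x|\le r\}$.
\item[(iii)] Two ground states which agree on $\{r\le|y-x|\le r+10D\}$ agree on $B(x,r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call the plane of layer $k$ of a ground state a \emph{fault} if $w_{k-1}\ne w_k$. The faults cut space into slabs, and on each closed slab the ground state agrees with a lattice coset. Near any point $y$, these data can be read off in $B(y,5D)$. Indeed, the points on faults are those whose neighbours are not centrally symmetric, and the fault is spanned by the neighbours which come in opposite pairs. The coset is generated by any cell of the slab.

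Moreover, a fault and the coset on one side determine the coset on the other side. The next layer must be shifted by $\pm\frac13A(u_1+u_2)$, from above one class of triangles of the fault layer to above the other class.

Let $U$ be the open ball or shell in (i) or (ii), shrunk by $1$. Faults and cosets are then well defined locally on $U$, and the coset is locally constant off the faults. The intersection of a plane with $U$ is connected. So a plane which is a fault at one point of $U$ is a fault at all its points in $U$, and two such planes cannot cross in $U$.

Faults have finitely many directions. Hence, for large $q$, two non-parallel faults meeting $B(x,r+1)$ would intersect in a line meeting $B(x,qr/2)$, and this line would pass through $U$. So the faults meeting $U\cap B(x,r+1)$ are parallel. They cut this set into connected pieces, each carrying a single coset. If there is no fault, that coset is the required ground state. Otherwise take $A$ from a local ground state at one fault. By the previous paragraph, the successive cosets belong alternately to $AL_+$ and $AL_-$, and they fit together to a ground state. This proves (i) and (ii).

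For (iii), the two ground states have the same faults and cosets along the sphere of radius $r+5D$. Every fault or slab which meets $B(x,r)$ also meets this sphere.
\end{proof}

\begin{lemma}\label{determined}
Suppose that two $D$-packings agree outside a finite set, have the same set $S$ of incorrect sites, and agree on $S$. Then they are equal.
\end{lemma}

\begin{proof}
Otherwise let $x$ be the lexicographically first site at which they differ. On $B(x,10D)$ they agree with ground states $\sigma$ and $\sigma'$. These have lexicographically negative periods $g$ and $g'$ of length at most $2D$. Then
\[
1_\sigma(x)=1_\sigma(x+g)=1_{\sigma'}(x+g)=1_{\sigma'}(x+g+g').
\]
In the same way $1_{\sigma'}(x)=1_\sigma(x+g+g')$. The two right-hand sides are equal, a contradiction.
\end{proof}

\section{Summing over isolated defects}\label{sec:islands}

Put $\beta=\log\lambda$, $\alpha=c_D\beta/2$ and $b=\alpha/8$. Fix integers $R_0\ge20D$ and $M\ge2000q$, and let $R_k=M^kR_0$. We always assume that $\beta$ is large in terms of $D$ and $M$.

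For a finite set $I$ of sites, let $I^{[r]}$ be the set of sites within distance $r$ of $I$. Let $N_j(I)$ be the least number of balls of radius $R_j$ covering $I$, and put
\[
\|I\|_k=\sum_{j=0}^k(j+1)N_j(I).
\]
Fix nested partitions of $\Z^3$ into \emph{$j$-cubes} of side $R_j$. The set $I$ meets at most $27N_j(I)$ of the $j$-cubes. We can describe $I$ from the top down, by listing for each cube that it meets which subcubes it meets. Hence there is $\kappa=\kappa(D,M)$ such that, for every $k$ and every finite family $\mathcal C$ of $k$-cubes,
\begin{equation}\label{kraft}
\sum_I2^{|I|}e^{-\kappa\|I\|_k}\le1 ,
\end{equation}
the sum being over the sets $I$ which meet exactly the $k$-cubes in $\mathcal C$.

A \emph{$k$-island} of $\omega$ is a non-empty set $I\subset S(\omega)$ with
\[
\diam I\le R_k\qquad\text{and}\qquad\dist(I,S(\omega)\setminus I)>R_{k+1}/3 .
\]
Take $x\in I$. By Lemma~\ref{patch}(ii), $\omega$ agrees with a ground state $\sigma$ on $\{2R_k\le|y-x|\le100R_k\}$. To \emph{heal} $I$ is to replace $\omega$ by $\sigma$ on $B(x,2R_k)$. The result $\omega'$ is a $D$-packing with $S(\omega')=S(\omega)\setminus I$. By Lemma~\ref{patch}(iii) it does not depend on $x$ or $\sigma$. It differs from $\omega$ only in the \emph{core} $I^{[2R_k]}$.

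Let $n(I)$ be the net number of points gained by healing. Insert the island with a very long period into a periodic ground state which agrees with $\sigma$ near $x$. Then \eqref{peierls} gives
\begin{equation}\label{gain}
n(I)\ge c_D|I| .
\end{equation}

We shall construct, by induction on $k$, functions $\phi_{k,Y}(\omega)$ indexed by the finite connected sets $Y\subset\Z^3$. Given those of levels $j<k$, define the \emph{weight} of a $k$-island by
\[
\log\operatorname{wt}(I)=-\beta n(I)+\sum_{j<k}\ \sum_{Y\subset I^{[R_{k+1}/10]}}\bigl(\phi_{j,Y}(\omega)-\phi_{j,Y}(\omega')\bigr).
\]
Call the island \emph{light} if $\operatorname{wt}(I)\le e^{-b\|I\|_k}$.

Let $\Lambda$ be a cube of side $n$. Let $\X_k$ be the set of $D$-packings contained in $\Lambda$ which have no light $j$-island for any $j<k$. All sites outside $\Lambda$ are incorrect for these packings, so their islands lie well inside $\Lambda$. Healing a $k$-island does not affect the existence or the weight of islands of level at most $k$ disjoint from it. So healing all light $k$-islands maps $\X_k$ to $\X_{k+1}$. For $\omega\in\X_0$, we write $\omega_k$ for its image in $\X_k$.

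\begin{prop}\label{expansion}
The functions $\phi_{k,Y}$ can be chosen independently of $\Lambda$ so that the following hold.
\begin{enumerate}
\item[(A)] The value $\phi_{k,Y}(\omega)$ depends only on $\omega\cap Y$, and it vanishes if $\omega\cap Y=\emptyset$. The family is invariant under translations and under $x\mapsto-x$.
\item[(B)] With $b_k=(k+1)b/20$, every ball $B$ of radius $R_{k+1}$ satisfies
\[
\sum_{Y\cap B\ne\emptyset}\|\phi_{k,Y}\|_\infty\,e^{b_kN_{k+1}(Y)}\le1 .
\]
\item[(C)] With $\Phi_k=\sum_{j<k}\sum_Y\phi_{j,Y}$, every $\xi\in\X_k$ satisfies
\[
\sum_{\omega\in\X_0:\ \omega_k=\xi}\lambda^{|\omega|}=\lambda^{|\xi|}e^{\Phi_k(\xi)} .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Statement (C) is trivial for $k=0$. Assume (A) and (B) below level $k$, and (C) at level $k$. Write $N=N_{k+1}$.

\medskip\noindent\textit{Step 1: the fibres.} An \emph{insertion} into a $D$-packing $\xi$ is a $D$-packing with a light $k$-island $I$, such that healing $I$ gives $\xi$ and $I$ contains no light island of lower level. The possible insertions with a given $I$, and their weights, depend only on $\xi$ in $I^{[R_{k+1}]}$. By Lemma~\ref{determined} there are at most $2^{|I|}$ of them.

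The preimages in $\X_k$ of $\xi\in\X_{k+1}$ are exactly the packings $\xi^\Gamma$ obtained by performing a family $\Gamma$ of insertions whose islands are more than $R_{k+1}/3$ apart. So (C) at level $k+1$ amounts to $\sum_Y\phi_{k,Y}(\xi)=\log\Xi$, where
\[
\Xi=\sum_\Gamma\lambda^{|\xi^\Gamma|-|\xi|}e^{\Phi_k(\xi^\Gamma)-\Phi_k(\xi)}
=\sum_\Gamma\ \prod_{I\in\Gamma}\operatorname{wt}(I)\prod_{j<k}\prod_Ye^{\psi_{j,Y}(\Gamma)} .
\]
Here $\psi_{j,Y}(\Gamma)=0$ if $Y\subset I^{[R_{k+1}/10]}$ for some island $I$ of $\Gamma$, and otherwise $\psi_{j,Y}(\Gamma)=\phi_{j,Y}(\xi^\Gamma)-\phi_{j,Y}(\xi)$. For $\psi_{j,Y}(\Gamma)$ to be non-zero, $Y$ must meet a core and have diameter at least $R_{k+1}/20$. We call sets of this diameter \emph{long}.

\medskip\noindent\textit{Step 2: polymers.} Write $e^\psi=1+(e^\psi-1)$ and expand. Each term is a product over \emph{pieces} of two kinds: insertions, with support $I^{[R_{k+1}]}$, and pairs $(j,Y)$ with long support $Y$. Group the pieces into connected families according to the overlap of their supports. The term factorizes over these families. So $\Xi$ is the partition function of a gas of disjoint connected sets $Z$, whose activities $\zeta(Z)$ depend only on $\xi\cap Z$.

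Give a piece $P$ the majorant $u_P=2^{|I|}e^{-b\|I\|_k}$ in the first case, where we merge all insertions with the same $I$. In the second case let $u_P=4\|\phi_{j,Y}\|_\infty$. We claim that, for every ball $B$ of radius $R_{k+1}$,
\begin{equation}\label{pieces}
\sum_{P\cap B\ne\emptyset}u_P\,e^{(b_k+2)N(P)}\le1 .
\end{equation}
For pieces of the first kind, $N(P)\le8$ and $\|I\|_k\ge k+1$. By \eqref{kraft} they contribute $O(e^{-b/10})$, uniformly in $k$.

For the second kind put $i=k-j$. A long connected set satisfies $N_{j+1}(Y)\ge M^iN(Y)/200$. Indeed, $Y$ contains $N(Y)$ points at mutual distances greater than $R_{k+1}$, and from each of them a path in $Y$ runs to distance $R_{k+1}/40$. Since $k+1\le(i+1)(j+1)$, it follows that
\[
b_jN_{j+1}(Y)\ge(b_k+2)N(Y)+bM^i/8000 .
\]
Cover $B$ by $O(M^{3i})$ balls of radius $R_{j+1}$ and use (B) at level $j$. These pieces then contribute $O(\sum_{i\ge1}M^{3i}e^{-bM^i/8000})$, and \eqref{pieces} follows for large $b$.

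\medskip\noindent\textit{Step 3: conclusion.} Put $y_P=u_Pe^{(b_k+1)N(P)}$. The sum of $\prod y_{P'}$ over the connected families containing $P$ is at most $y_Pe^{N(P)}$. This follows from \eqref{pieces} by induction on the maximal size of the family: deleting $P$ leaves connected families, each of which meets one of $N(P)$ balls. Since $N$ is subadditive, we obtain
\[
\sum_{Z\cap B\ne\emptyset}\|\zeta(Z)\|_\infty\,e^{(b_k+1)N(Z)}\le1 .
\]
Consequently the same sum over the sets $Z$ meeting a given finite set $Z_0$ is at most $N(Z_0)$. This is the hypothesis of the Koteck\'y--Preiss theorem \cite{KP}. That theorem expresses $\log\Xi$ as an absolutely convergent sum over clusters. It also shows that the absolute weights of the clusters meeting $Z_0$, each multiplied by $e^{b_k\sum N(Z)}$, have sum at most $N(Z_0)$.

Let $\phi_{k,Y}$ be the total weight of the clusters with union $Y$. Then (B) is the case $Z_0=B\cap\Z^3$, applied with the activities $\|\zeta(Z)\|_\infty$. Property (A) follows from the construction, since every polymer contains an insertion.
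\end{proof}

A connected set satisfies $\diam Y\le3R_{j+1}N_{j+1}(Y)$. So for large $b$, property (B) implies
\begin{equation}\label{decay}
\sum_{j\ge0}\sum_{Y\ni0}\|\phi_{j,Y}\|_\infty(1+\diam Y)^{10}\le1 .
\end{equation}

\section{Crystallization for Gibbs measures}\label{sec:gibbs}

Fix $K\ge0$. For a $D$-packing $\omega$ and $v\in\omega$, put
\[
f(v,\omega)=\sum_{j<K}\sum_{Y\ni v}\frac{\phi_{j,Y}(\omega)}{|\omega\cap Y|}.
\]
Then $\Phi_K(\omega)=\sum_vf(v,\omega)$ for finite $\omega$. By \eqref{decay}, $|f|\le1$, and changing $\omega$ outside $B(v,r)$ changes $f$ by at most $2(1+r)^{-10}$. Let $p\in[-1,1]$ be the supremum, over periodic ground states $\sigma$, of the mean value of $f(\cdot,\sigma)$.

Our first lemma measures locally how far a ground state falls short of $p$. The constants in the two lemmas of this section do not depend on $K$ or $\lambda$.

\begin{lemma}\label{mane}
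On each ground state $\sigma$ there are a function $a_\sigma\ge0$ and an antisymmetric function $J_\sigma$, supported on pairs of points at distance at most $2D$, such that
\[
f(v,\sigma)=p-a_\sigma(v)+\sum_{v'}J_\sigma(v,v').
\]
Both are bounded and covariant under translations. If two ground states agree on $B(v,r)$, their values of $a$ and $J$ at $v$ differ by $O((1+r)^{-8})$.
\end{lemma}

\begin{proof}
For lattice cosets take $J_\sigma=0$. Any other ground state determines its layer lattice $AH$ and the pair $\{AL_+,AL_-\}$. Choose one matrix $A$ for each such datum, and put $F(w)=f(0,A\mathcal P(w))$. Let $\mathsf T$ be the left shift and let $w^*_k=w_{-k-1}$. Since $-\mathcal P(w)=\mathcal P(w^*)$, we have $F(w^*)=F(w)$.

We recall the standard construction of a sub-action. Let $\hat w$ be $w$ with all letters of negative index replaced by $+$, and set
\[
U_0(w)=\sum_{i\ge0}\bigl(F(\mathsf T^iw)-F(\mathsf T^i\hat w)\bigr),\qquad F^+=F-U_0+U_0\circ\mathsf T .
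\]
Then $F^+$ depends only on $(w_k)_{k\ge0}$. Changing letters of index $|k|\ge l$ changes $U_0$ and $F^+$ by $O(l^{-9})$. On one-sided words define
\[
U_1(w)=\sup\Bigl\{\sum_{i<l}\bigl(F^+(\mathsf T^iw')-p\bigr):\ l\ge0,\ \mathsf T^lw'=w\Bigr\}.
\]
This is bounded, by comparison of $w'$ with the periodic repetition of its first $l$ letters. Also $U_1(\mathsf Tw)\ge U_1(w)+F^+(w)-p$. Hence $U=U_1-U_0$ satisfies $F-p\le U\circ\mathsf T-U$, and changing letters of index $|k|\ge l$ changes $U$ by $O(l^{-8})$.

Now let $G(w)=\frac12(U(\mathsf Tw)-U(w^*))$. Then
\[
F(w)-p\le G(w)+G(w^*),\qquad G((\mathsf Tw)^*)=-G(w),
\]
and $G$ vanishes on constant words. If $\sigma=v+A\mathcal P(w)$, let $J_\sigma(v,v')$ be $G(w)/3$ for the three neighbours $v'$ in the next layer, $G(w^*)/3$ for the three in the previous layer, and zero otherwise. This function is antisymmetric, and the resulting $a_\sigma$ is non-negative.

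Finally, let two ground states agree on $B(v,r)$, with $r$ large. If a fault meets $B(v,r/2)$, they have the same $A$, and their words agree for $|k|\le cr$. Otherwise both words are constant for $|k|\le cr$, and both values of $J$ are $O(r^{-8})$.
\end{proof}

We transfer these functions to $\omega\in\X_K$. For $v\in\omega$, choose a ground state $\sigma_v$ which agrees with $\omega$ on a ball about $v$ of largest integer radius. For $v,v'\in\omega$ put
\[
a(v)=a_{\sigma_v}(v),\qquad J(v,v')=\tfrac12\bigl(J_{\sigma_v}(v,v')-J_{\sigma_{v'}}(v',v)\bigr),
\]
undefined terms being zero. Then $J$ is antisymmetric, and Lemmas~\ref{patch}(i) and~\ref{mane} give
\begin{equation}\label{calibration}
f(v,\omega)=p-a(v)+\sum_{v'}J(v,v')+O\bigl((1+\dist(v,S(\omega)))^{-8}\bigr).
\end{equation}
Define the \emph{cost} of a set $W$ by
\[
\nu(W)=\alpha\,|S(\omega)\cap W|+\sum_{v\in\omega\cap W}a(v).
\]
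This is a non-negative measure. We show next that every defect which has survived the healing is surrounded by a large cost.

\begin{lemma}\label{cost}
If $\omega\in\X_K$, $x\in S(\omega)$ and $k\le K$, then $\nu(B(x,R_k/2))\ge2^k\alpha$.
\end{lemma}

\begin{proof}
The case $k=0$ is clear. Suppose that the bound holds up to level $k$. A finite set $I\subset S(\omega)$ contains $N_j(I)$ points at mutual distances greater than $R_j$. So for $j\le k$ we have $\nu(I^{[R_k]})\ge2^j\alpha N_j(I)$. Since $\sum(j+1)2^{-j}=4$ and $\alpha=8b$, this yields
\begin{equation}\label{size}
\nu(I^{[R_k]})\ge2b\,\|I\|_k .
\end{equation}

Let $k<K$ and $I=S(\omega)\cap B(x,R_{k+1}/3+R_k)$. If $\diam I>R_k$, then $B(x,R_{k+1}/2)$ contains two disjoint balls of radius $R_k/2$ about incorrect sites, and we are done. Otherwise $I$ is a $k$-island, and it is not light because $\omega\in\X_K$. Let $\sigma$ and $\omega'$ be as in the definition of healing. Put $B=B(x,4R_k)$ and $a_\sigma(B)=\sum_{v\in\sigma\cap B}a_\sigma(v)$.

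The sum in the definition of $\operatorname{wt}(I)$ differs from $\Phi_K(\omega)-\Phi_K(\omega')$ by $O(1)$. Indeed, the omitted terms meet the core, and they are either long or of level at least $k$, so \eqref{pieces} and (B) apply.

Now write this difference as a sum of values of $f$. The points outside $B$ contribute $O(1)$. Inside $B$ we use \eqref{calibration} for $\omega$ and Lemma~\ref{mane} for $\omega'$. By antisymmetry, only the $O(R_k^2)$ values of $J$ on pairs leaving $B$ remain, and on these pairs $J-J_\sigma=O(R_k^{-8})$. Therefore, by \eqref{gain},
\[
\log\operatorname{wt}(I)\le-(\beta+p)\,n(I)-\sum_{v\in\omega\cap B}a(v)+a_\sigma(B)+O(|I|)\le-\nu(B)+a_\sigma(B).
\]
As $I$ is not light, \eqref{size} shows that the left-hand side exceeds $-\nu(B)/2$. Hence
\[
a_\sigma(B)\ge\nu(B)/2\ge2^{k-1}\alpha .
\]
The ground state $\sigma$ has a period $g$ with $9R_k\le|g|\le10R_k$. The five balls $B+ig$, $1\le i\le5$, are disjoint, and $\omega$ agrees with $\sigma$ within distance $R_k$ of them. Each therefore has cost at least $a_\sigma(B)-O(1)$. Their total cost is at least $2^{k+1}\alpha$, and they lie in $B(x,R_{k+1}/2)$.
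\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\P$ be the probability measure on $\X_0$ given by $\P(\omega)=\lambda^{|\omega|}/\mathcal Z$. We let the side $n$ of $\Lambda$ tend to infinity, with $\lambda$ and $K$ fixed.

\medskip\noindent\textit{Step 1: surviving defects are rare.} Let $\xi\in\X_K$ and $S=S(\xi)\cap\Lambda$. Repeating $\xi$ periodically, with gaps of bounded width, we get from \eqref{peierls} that $|\xi|\le n^3/m-c_D|S|+O(n^2)$. Summing \eqref{calibration} then gives
\[
\beta|\xi|+\Phi_K(\xi)\le(\beta+p)\,n^3/m-\nu(\Lambda)+O(n^2).
\]
If $\sigma$ is a periodic ground state, then $\sigma\cap\Lambda$ has no islands, so it belongs to $\X_K$. By (C) and the definition of $p$,
\[
\log\mathcal Z\ge(\beta+p)\,n^3/m-o(n^3).
\]
By Lemma~\ref{cost}, inequality \eqref{size} holds with $k=K$. Using (C) once more, we conclude that
\[
\P(\omega_K=\xi)\le\exp\bigl(-2b\|S\|_K+o(n^3)\bigr).
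\]
By Lemma~\ref{determined}, at most $2^{|S|}$ packings $\xi$ have a given $S$. So by \eqref{kraft}, the probability that $S$ meets exactly the $K$-cubes of a given family $\mathcal C$ is at most
\[
\theta_K^{2|\mathcal C|}e^{o(n^3)},\qquad\text{where }\theta_K=e^{-(K+1)b/54}.
\]
Let $\ell$ be the number of $K$-cubes meeting $\Lambda$. The expectation of $\theta_K^{-|\mathcal C|}$ is then at most $(1+\theta_K)^\ell e^{o(n^3)}$. By Markov's inequality, $|\mathcal C|\le\theta_K\ell$, except with probability exponentially small in $n^3$. In that case at most $125\theta_Kn^3+O(n^2)$ sites of $\Lambda$ are within $2R_K$ of $S(\omega_K)$.

\medskip\noindent\textit{Step 2: forbidden differences.} The differences of the points of a ground state lie in the lattice
\[
A\bigl(H+\tfrac13\Z(u_1+u_2)+\Z u_3\bigr).
\]
This lattice has minimal distance at least $(D-1)/\sqrt3>D/2$. It contains a sublattice of $\Z^3$ of index $m$, and hence it contains $m\Z^3$. So a vector $x$ with $0<\dist(x,m\Z^3)\le D/2$ is not a difference of two points of any ground state.

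Fix such an $x$, and take $K$ with $R_K\ge q\max\{|x|,20D\}$. Suppose that $y$ and $y+x$ belong to $\omega$. If both belong to $\omega_K$, then $y$ is within $R_K$ of $S(\omega_K)$, by Lemma~\ref{patch}(i). Otherwise one of them was removed at some level $k<K$, and it lies within $2R_k$ of $S(\omega_k)$. We apply Step 1 at each of the levels $0,\dots,K$. Except with probability exponentially small in $n^3$, it gives
\begin{equation}\label{pairs}
|\{y\in\omega:\ y+x\in\omega\}|\le250\,n^3\sum_{k\ge0}\theta_k+O(n^2)\le\lambda^{-\gamma_D}n^3,
\end{equation}
where $\gamma_D=c_D/1000$. For large $\lambda$, the probability that $|\omega|<n^3/(2m)$ is also exponentially small in $n^3$, since it is at most $2^{n^3}\lambda^{-n^3/(2m)+O(n^2)}$.

\medskip\noindent\textit{Step 3: conclusion.} A boundary condition can only forbid sites within distance $D$ of the complement of $\Lambda$. It therefore reduces $\mathcal Z$ by a factor of at most $(1+\lambda)^{O(n^2)}$. So under any Gibbs measure $\mu$, the law of $\omega\cap\Lambda$ is at most $e^{O(n^2)}\,\P$. Thus $\omega\cap\Lambda$ satisfies \eqref{pairs} and has at least $n^3/(2m)$ points, with $\mu$-probability tending to $1$. If $\mu$ is translation invariant, taking expectations gives the two inequalities of the theorem.

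An extremal Gibbs measure has a trivial tail field, so its correlations decay at infinity \cite[Chapter~7]{Geo}. If it were translation invariant, we would have
\[
\mu(0\in\omega,\ x\in\omega)\longrightarrow\mu(0\in\omega)^2\ge\frac1{4m^2}\qquad\text{as }|x|\to\infty .
\]
This is impossible along $x=(jm+1,0,0)$ once $\lambda^{-\gamma_D}<1/(4m^2)$. Extremal Gibbs measures exist, and their translates are again Gibbs measures. Hence the Gibbs measure is not unique.
\end{proof}

\end{document}
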